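\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{examp}{Example}[section]
\newtheorem{rem}{Remark}[section]
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\dif{\partial}
\def\La{\Lambda}
\def\fa{{\mathfrak a}}
\def\fe{{\mathfrak e}}
\def\fg{{\mathfrak g}}
\def\bH{{\mathbf H}}
\def\bu{{\mathbf u}}
\def\bff{{\mathbf f}}
\def\cS{{\mathcal S}}
\def\cL{{\mathcal L}}
\def\cF{{\mathcal F}}
\def\Div{\operatorname{div}}

\title{On the interface between a field-free plasma and a vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the free surface of a perfectly conducting incompressible fluid in potential flow, which contains no magnetic field and is pressed by a vacuum magnetic field. The problem is three dimensional and has no surface tension. The non-collinearity condition, on which the existence theory with a non-trivial vacuum field rests, fails here at every point. We prove that the nonlinear Cauchy problem is $C^\infty$ well-posed if, at each point of the initial surface, either the Rayleigh--Taylor sign condition holds or the vacuum field turns relative to the fluid. It is ill-posed if at some point the sign is strictly wrong and the field does not turn. In particular the problem can be well-posed although all its frozen coefficient problems are ill-posed. The proof adapts a weight used by Nishitani for operators whose propagation cone is transversal to the characteristic manifold.
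\end{abstract}

\section{Introduction}

Let
\[
\Gamma(t)=\{x_3=\eta(t,x)\},\qquad x=(x_1,x_2)\in\T^2,\quad |\eta|<1,
\]
separate a plasma in $\{-1<x_3<\eta\}$ from a vacuum in $\{\eta<x_3<1\}$, and put $N=(-\nabla\eta,1)$. We use the sharp boundary model, in which the plasma is a perfectly conducting ideal incompressible fluid of density one with no magnetic field inside. Its velocity is the gradient of a harmonic function $\varphi$ with $\dif_3\varphi=0$ on $x_3=-1$. We write
\[
\psi=\varphi|_\Gamma,\qquad (V,Z)=\nabla_{x,x_3}\varphi|_\Gamma\in\R^2\times\R,\qquad G(\eta)\psi=N\cdot(V,Z).
\]
The vacuum field $\bH$ is the solution of
\begin{equation}
\label{eq:vac}
\operatorname{curl}\bH=0,\quad \Div\bH=0,\quad N\cdot\bH|_\Gamma=0,\quad (\bH_1,\bH_2)|_{x_3=1}=J,
\end{equation}
where the given smooth field $J(t,x)$, with $\dif_1J_2=\dif_2J_1$, represents the external currents. On $\Gamma$ the fluid pressure equals $|\bH|^2/2$. With gravity $g\in\R$ of either sign, the equations for $U=(\eta,\psi)$ are
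\begin{equation}
\label{eq:main}
\left\{\begin{array}{l}
\cF_1(U)=\dif_t\eta-G(\eta)\psi=0,\\[3pt]
\cF_2(U)=\dif_t\psi+g\eta+\frac12|\nabla\psi|^2-\frac12(1+|\nabla\eta|^2)Z^2+\frac12|\bH|^2\big|_\Gamma=0.
\end{array}\right.
\end{equation}
We denote by $\|\cdot\|_s$ the norm of $H^s(\T^2)$ and put $\|\cdot\|=\|\cdot\|_0$.

\begin{definition}
\label{def:wp}
We call \eqref{eq:main} $C^\infty$ well-posed at $U_0\in C^\infty(\T^2)^2$ if there is $t_0>0$ with the following properties. Every $U_0'$ in a $C^\infty$ neighborhood of $U_0$ is the initial value of a unique smooth solution $U'$ on $[0,t_0]$. Moreover, if $U$ is the solution issued from $U_0$, then for every $l$ there are $k$ and $C$ such that
\begin{equation}
\label{eq:lip}
\sup_{[0,t_0]}\|U'-U\|_l\leq C\|U_0'-U_0\|_k
\end{equation}
for $U_0'$ near $U_0$.
\end{definition}

Let $B=(\bH_1,\bH_2)|_\Gamma$ and set
\[
T=\dif_t+V\cdot\nabla,\qquad X=B\cdot\nabla,\qquad \fa=g+TZ+\tfrac12\dif_3|\bH|^2\big|_\Gamma .
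\]
For a solution, $\fa$ is the jump across $\Gamma$ of the vertical derivative of the total pressure.

We recall what is known without surface tension, allowing for the moment a magnetic field ${\mathbf h}$ in the plasma. One group of existence theorems assumes the non-collinearity condition
\begin{equation}
\label{eq:nc}
{\mathbf h}\times\bH\neq0\quad\text{on }\Gamma.
\end{equation}
These are due to Secchi and Trakhinin \cite{ST} for compressible plasmas and to Sun, Wang and Zhang \cite{SWZ} for incompressible ones. A second group assumes $\bH=0$ and the Rayleigh--Taylor sign condition
\begin{equation}
\label{eq:rt}
\fa>0\quad\text{on }\Gamma;
\end{equation}
see Gu and Wang \cite{GW} and Trakhinin and Wang \cite{TW}. For $\bH\neq0$ under \eqref{eq:rt}, Trakhinin \cite{Tr} estimated the problem linearized at states with collinear non-zero fields, and Hao \cite{Hao} studied a priori bounds. As far as we know, the existence of three dimensional solutions without symmetry has remained open when $\bH\neq 0$ and \eqref{eq:nc} fails. It is also shown in \cite{Tr} that the frozen coefficient problem is ill-posed when both conditions are violated.

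Here ${\mathbf h}=0$, so \eqref{eq:nc} holds nowhere. The commutator $[T,X]$ is a vector field on $\T^2$, and we introduce
\[
\fe=\det\big(X,[T,X]\big)=\det\big(B,\,TB-XV\big).
\]
Thus $\fe\neq0$ means that the field lines turn relative to the material lines of $\Gamma$. Through \eqref{eq:main}, the values of $\fa$ and $\fe$ at $t=0$ are determined by $U_0$ and $J$. Our results are as follows.

\begin{theorem}
\label{thm:wp}
Let $U_0$ be smooth with $|\eta_0|<1$. Assume that at $t=0$
\begin{equation}
\label{eq:S}
\text{at every point of $\T^2$, either $\fa>0$ or $\fe\neq0$.}
\end{equation}
Then \eqref{eq:main} is $C^\infty$ well-posed at $U_0$, and the solution is a smooth tame function of the initial value.
\end{theorem}

\begin{theorem}
\label{thm:ip}
Assume that at $t=0$ there is a point where $\fa<0$ and $\fe=0$. Then \eqref{eq:main} is not $C^\infty$ well-posed at $U_0$.
\end{theorem}

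In other words, the problem is well-posed if $\fa+i\fe$ avoids $(-\infty,0]$ and ill-posed if it meets $(-\infty,0)$. No smallness is assumed, and $\bH$ may have zeros on $\Gamma$.

\begin{examp}
\label{ex:static}
Let $J=(1,0)$, $g>0$ and $\eta_0=0$. For small $\psi_0$ we have $\fa>0$, so Theorem \ref{thm:wp} applies. Formula \eqref{eq:dH} below gives
\[
\fe|_{t=0}=-(1+\tanh^2|D|)\,\dif_1\dif_2\psi_0 .
\]
So even near rest $\fe$ is in general non-zero and changes sign.
\end{examp}

\begin{examp}
\label{ex:rot}
Let $g<0$, so that the plasma lies on top of the vacuum, and let $J=(\cos\Omega t,\sin\Omega t)$. Then $\eta=0$, $\psi=-t/2$ is a solution, with $\fa=g$ and $\fe=\Omega$. Both \eqref{eq:nc} and \eqref{eq:rt} fail everywhere. For $\Omega=0$ the problem is ill-posed at $U_0=0$. For every $\Omega\neq0$ it is well-posed at all data near $0$. Stabilization by a rotating field is an old idea in plasma physics, where it was studied for linear modes \cite{BGR,Troy}. Our statement is local in time and does not assert stability for large times.
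\end{examp}

\section{Motivation, the flat interface}

This section only explains the choice of weight, and the proofs do not depend on it. Linearize at the solution of Example \ref{ex:rot} and take the Fourier transform in $x$. Up to harmless terms one finds
\begin{equation}
\label{eq:ode}
\ddot u+(b^2+m)u=0,\qquad b=B(t)\cdot\xi,\quad m=\fa|\xi|.
\end{equation}
Put $e=\dot b$. The principal symbol $\tau^2-b^2$ has double characteristics on $\Sigma=\{\tau=b=0\}$, and its propagation cone is transversal to $\Sigma$ exactly when $e\neq0$. If $\fa<0$, solutions grow at the rate $|\xi|^{1/2}$ as long as $|b|\lesssim|\xi|^{1/2}$. Under transversality this lasts only for a time $O(|\xi|^{-1/2})$. The theorems confirm the following picture.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Sign of $\fa$&Crossing of $\Sigma$&Frozen problem&Problem \eqref{eq:main}\\
\hline\hline
$\fa>0$&arbitrary&well-posed&well-posed\\
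\hline
$\fa<0$&transversal&ill-posed&well-posed\\
\hline
$\fa<0$&not transversal&ill-posed&ill-posed\\
\hline
\end{tabular}
\end{center}
\medskip

The first row already presents a difficulty. The derivative of the energy $|\dot u|^2+(b^2+m)|u|^2$ contains $2be|u|^2$, which can be $|\xi|^{1/2}$ times the energy.

Nishitani \cite{Ni} turns transversality into an energy estimate as follows. He takes a function $\phi$ that vanishes on $\Sigma$ and increases along the propagation cone. He regularizes $|\phi|$ to $\omega=(\phi^2+\langle\xi\rangle^{-2\delta})^{1/2}$ and uses a weight built on $\log(\phi+\omega)$, so that the damping is concentrated where the roots meet. We take $\phi=b/\langle\xi\rangle$ and $\delta=1/2$. By Example \ref{ex:static}, $\Sigma$ is crossed in both directions and transversality is lost in between. We therefore use
\begin{equation}
\label{eq:theta0}
\theta=\frac{e}{\langle\xi\rangle}\tanh\log\big(\langle\xi\rangle^{1/2}(\phi+\omega)\big)=\frac{e}{\langle\xi\rangle}\,\frac{\phi}{\omega}.
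\end{equation}
The hyperbolic tangent keeps the weight bounded. The factor $e$ gives the damping the right sign everywhere, but makes it proportional to $e^2$. The task is then to arrange that every large error also contains the factor $e^2$. This is done by a Liouville--Green transformation with a modified frequency, which exists because of \eqref{eq:S}.

\begin{rem}
If $e\neq0$ on $\Sigma$, then \eqref{eq:ode} is effectively hyperbolic with smooth roots, and the $C^\infty$ well-posedness of such linear equations goes back to Ivrii \cite{Iv}. Theorem \ref{thm:ip} is a necessary condition of the type found by Ivrii and Petkov \cite{IP}.
\end{rem}

\begin{rem}
We do not decide the borderline case $\fa=\fe=0$. We also do not treat plasmas with vorticity or with an interior field. For those, existence without \eqref{eq:nc} is not settled here.
\end{rem}

\section{Preliminaries}

Let $\Psi^r$ be the space of classical pseudodifferential operators of order $r$ on $\T^2$, depending smoothly on $t$. We write $c^w$ for the Weyl quantization of a symbol $c$ that is periodic in $x$. Put $G_+(\eta)f=-N\cdot\nabla_{x,x_3}\chi|_\Gamma$, where $\chi$ is harmonic in the vacuum, equals $f$ on $\Gamma$ and vanishes on $x_3=1$.

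After the two domains are flattened, the following facts belong to the standard theory of elliptic boundary problems with parameters; see \cite[Chapter 7]{Ta}, \cite[Section 3]{La} and \cite[Section II.3.3]{Ha}.

\begin{lemma}
\label{lem:dn}
\begin{description}
\item{\rm(i)} $G\geq0$ and $G_+>0$ are self-adjoint elements of $\Psi^1$ with the same principal symbol $\lambda_0=((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2)^{1/2}$. The operators $G$, $G_+$, $(G+1)^{-1}$, $G_+^{-1}$ depend smoothly on $\eta\in C^\infty$ as elements of $\Psi^{\pm1}$.
\item{\rm(ii)} Given $s$ and $l$, there is $d$ such that these operators, acting from $H^s$ to $H^{s\mp1}$, and the functions $V,Z,B,\dif_3|\bH|^2|_\Gamma\in C^l$ depend smoothly on $(\eta,\psi,J)\in C^d$.
\item{\rm(iii)} The corresponding maps between spaces of smooth functions of $(t,x)$ are smooth tame. In particular so is $\cF=(\cF_1,\cF_2)$.
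\end{description}
\end{lemma}

We use the Nash--Moser theorem in the following form. It was applied to water waves in this way by Lannes \cite{La}.

\begin{theorem}[{\cite[Theorems II.3.1.1 and III.1.1.1]{Ha}}]
\label{thm:nm}
Let $\Phi$ be a smooth tame map from an open subset $\mathcal O$ of a tame Fr\'echet space to a tame Fr\'echet space. Assume that $d\Phi(U)$ is bijective for all $U\in\mathcal O$ and that $(U,f)\mapsto d\Phi(U)^{-1}f$ is continuous and tame. Then $\Phi$ is locally invertible, and its local inverses are smooth tame.
\end{theorem}

In the next two lemmas $U$ is any smooth function with $|\eta|<1$. It need not be a solution.

\begin{lemma}
\label{lem:lin}
For a variation $(\dot\eta,\dot\psi)$ put $u=\dot\eta$, $w=\dot\psi-Z\dot\eta$, $f_1=d\cF_1$ and $f_2=d\cF_2-Z\,d\cF_1$. Then
\begin{equation}
\label{eq:lin}
\left\{\begin{array}{l}
Tu+(\Div V)u-Gw=f_1,\\[2pt]
Tw+\fa u-XG_+^{-1}\Div(Bu)=f_2.
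\end{array}\right.
\end{equation}
\end{lemma}
\noindent
Proof: The shape derivative formula $d(G\psi)=Gw-\Div(Vu)$ of \cite{La} gives the first equation. Since $(1+|\nabla\eta|^2)Z=G\psi+\nabla\eta\cdot\nabla\psi$ and $V=\nabla\psi-Z\nabla\eta$, the variation of the non-magnetic part of $\cF_2$ is
\[
T\dot\psi+gu-ZV\cdot\nabla u-Z\,d(G\psi)=Tw+(g+TZ)u+Zf_1 .
\]
The variation of $\bH$ at a fixed point of space is $\nabla_{x,x_3}\dot\chi$, where $\dot\chi$ is harmonic and vanishes on $x_3=1$. Varying $N\cdot\bH|_\Gamma=0$ and using $\Div\bH=0$, we get $N\cdot\nabla_{x,x_3}\dot\chi=\Div(Bu)$. Hence
\begin{equation}
\label{eq:dH}
\dot\chi|_\Gamma=-G_+^{-1}\Div(Bu).
\end{equation}
Because $\bH$ is tangent to $\Gamma$, the variation of $\frac12|\bH|^2|_\Gamma$ is $X(\dot\chi|_\Gamma)+\frac12u\,\dif_3|\bH|^2$. This gives the second equation.
\qed

\medskip
From now on we use the symbols
\[
\La=\langle\xi\rangle,\quad b=B\cdot\xi,\quad e=\dif_tb+\{V\cdot\xi,b\}=(TB-XV)\cdot\xi,\quad m=\fa(1+\lambda_0^2)^{1/2}.
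\]

\begin{lemma}
\label{lem:red}
With $z=(G+1)w$, $f=f_1$ and $f'=(G+1)f_2$, the system \eqref{eq:lin} is equivalent to
\begin{equation}
\label{eq:red}
\left\{\begin{array}{l}
Tu=z+A_1u+A_2z+f,\\[2pt]
Tz=-(b^2+m)^wu+A_3z+A_4b^wu+A_5u+f',
\end{array}\right.
\end{equation}
where $A_2\in\Psi^{-1}$ and the other $A_i$ belong to $\Psi^0$.
\end{lemma}
\noindent
Proof: The first equation follows from $Gw=z-(G+1)^{-1}z$. For the second, apply $G+1$ to the second equation of \eqref{eq:lin}. We have $[T,G](G+1)^{-1}\in\Psi^0$ and $(G+1)\fa-m^w\in\Psi^0$. Since $(G+1)G_+^{-1}-1\in\Psi^{-1}$, we also have $(G+1)XG_+^{-1}-X\in\Psi^0$. It remains to note that $X-ib^w\in\Psi^0$ and $X^2+(b^2)^w\in\Psi^0b^w+\Psi^0$.
\qed

\section{Basic weights}

In this section and the next, and in Sections \ref{sec:basic} and \ref{sec:tame}, we assume that \eqref{eq:S} holds for all $t\in[0,t_0]$. We shall regard $b$ as an additional variable $\beta$, and we put
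\[
\nu=(\beta^2+\La)^{1/2}.
\]
On the graph $\beta=b(t,x,\xi)$ we have $\La^{1/2}\leq\nu\leq C\La$. There $\nu=\La\omega$, with $\phi=b/\La$ and $\omega=(\phi^2+\La^{-1})^{1/2}$.

\begin{definition}
Let $M=\nu^k\La^l$ with $k,l\in\R$. We denote by $\cS(M)$ the set of functions $F(\beta,t,x,\xi)$, smooth near the graph $\beta=b$, which on this graph satisfy
\[
|\dif_\beta^i\dif_{t,x}^{\gamma}\dif_\xi^\alpha F|\leq C_{i\gamma\alpha}M\nu^{-i}\La^{-|\alpha|}
\]
for all $i,\gamma,\alpha$. When $F$ is used as a symbol, we substitute $\beta=b$. We write $F^\bullet=e\,\dif_\beta F$.
\end{definition}

Thus $\beta,\nu\in\cS(\nu)$. The symbols $e$ and $m$ do not depend on $\beta$ and belong to $\cS(\La)\subset\cS(\nu^2)$. The energy estimate uses \eqref{eq:S} only through the next lemma.

\begin{lemma}
\label{lem:mu}
There are $C_0,c>0$ such that on the graph
\[
\mu^2:=\beta^2+m+C_0(1+e^2\nu^{-2})\geq c\,\nu^2 .
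\]
Consequently $\mu^r\in\cS(\nu^r)$ for all $r\in\R$.
\end{lemma}
\noindent
Proof: The linear forms $b$ and $e$ have a common zero $\xi\neq0$ exactly where $\fe=0$. By \eqref{eq:S} and compactness there is $\delta>0$ such that $m\geq\delta\La$ whenever $|\xi|\geq1$ and $|b|+|e|\leq2\delta\La$.

Let $|m|\leq c_1\La$. If $b^2\geq2c_1\La$, then $b^2+m\geq b^2/2\geq c\nu^2$. Otherwise $\nu^2\leq(2c_1+1)\La$, and $|b|\leq\delta\La$ for large $|\xi|$. In that case either $m\geq\delta\La$, or $|e|\geq\delta\La$ and hence $e^2\nu^{-2}\geq c\La$. A large $C_0$ covers the last alternative and also bounded $\xi$. The final assertion follows because $\mu^2\in\cS(\nu^2)$.
\qed

\medskip
We now define the weight \eqref{eq:theta0} and two auxiliary symbols:
\[
\theta=\frac e\La\,\frac\beta\nu,\qquad j=e\,\nu^{-3/2},\qquad \kappa=\frac{\mu^\bullet}{2\mu}.
\]

\begin{lemma}
\label{lem:id}
We have $\theta\in\cS(1)$, $j\in\cS(\nu^{1/2})$ and $\kappa\in\cS(\nu)$. There is a real $\rho\in\cS(1)$ such that
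\begin{equation}
\label{eq:id}
\theta^\bullet=j^2,\qquad \kappa^\bullet-\kappa^2-(\beta^2+m)=-\mu^2+\mu j^2\rho+C_0 .
\end{equation}
\end{lemma}
\noindent
Proof: The inclusions follow from $e\in\cS(\La)\subset\cS(\nu^2)$. The first identity follows from $\dif_\beta(\beta/\nu)=\La\nu^{-3}$. Since $e$ does not depend on $\beta$, the second holds with
\[
\rho=\nu^3\mu^{-1}\big(C_0\nu^{-2}+\tfrac12\dif_\beta^2\log\mu-\tfrac14(\dif_\beta\log\mu)^2\big),
\]
which lies in $\cS(1)$ by Lemma \ref{lem:mu}.
\qed

\section{Composition formula}

The symbols in $\cS(M)$ are of type $(1/2,1/2)$, for which the usual calculus gains nothing. However, they vary rapidly only across the hypersurface $b=0$, as in the second microlocal calculus of \cite{SZ}. To use this we put, for each $t$,
\[
\fg_0=|dx|^2+\La^{-2}|d\xi|^2,\qquad \fg=\La\,(d\phi)^2+\La^{1/2}\fg_0 .
\]
The terminology below is that of \cite[Sections 18.4--18.6]{Ho}.

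\begin{lemma}
\label{lem:metric}
The metric $\fg$ is slowly varying and $\sigma$ temperate, and
\[
h=(\sup\fg/\fg^\sigma)^{1/2}\leq C\La^{-1/4}.
\]
The weights $\La$ and $\nu$ are $\fg$ continuous and $\sigma,\fg$ temperate, and $\cS(M)\subset S(M,\fg)$.
\end{lemma}
\noindent
Proof: We have $\fg\leq C\La\fg_0$, and $\La\fg_0$ is its own $\sigma$ dual. Hence $\fg^\sigma\geq c\La\fg_0$. A covector of length at most one for $\fg$ has the form $r\La^{1/2}d\phi+\La^{1/4}\ell$, where $|r|\leq1$ and $\ell$ has length at most one for $\fg_0$. Because $\{\phi,\phi\}=0$, the symplectic product of two such covectors is $O(\La^{3/4}\La^{-1})$. This proves the bound for $h$.

Let $Y,Y'$ be points of phase space and put $r_0=\fg_{0,Y}(Y-Y')$. Suppose first that $r_0\leq c$ with $c$ small. Then $\La(Y)\approx\La(Y')$, and Taylor's formula for $\phi\in S(1,\fg_0)$ gives
\[
(\fg_{Y'}/\fg_Y)^{\pm1}\leq C(1+\La^{1/2}r_0),\qquad |\phi(Y')-\phi(Y)|\leq|d\phi_Y(Y'-Y)|+Cr_0 .
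\]
Put $r_1=\fg_Y(Y-Y')$. The right-hand sides are bounded by $C(1+r_1)$ and $C\La^{-1/2}(r_1^{1/2}+r_1)$ respectively. Since $\omega\geq\La^{-1/2}$ and $\fg\leq C\fg^\sigma$, this proves slow variation, the continuity of the weights, and temperance for such pairs.

If $r_0>c$, then $\fg^\sigma\geq c\La\fg_0$ gives $\La(Y)+\La(Y')\leq C\fg^\sigma_Y(Y-Y')$. All the ratios in question are bounded by powers of $\La(Y)+\La(Y')$, so temperance holds in this case too.

Finally, $db=\La\,d\phi+b\,d\log\La$ has length $O(\nu)$ for $\fg$. For $k\geq2$ the norm of $d^kb$ is $O(\La^{1-k/4})=O(\nu)$. Thus $b\in S(\nu,\fg)$, and the inclusion follows from the chain rule.
\qed

\medskip
We may therefore apply \cite[Theorems 18.5.4 and 18.6.3]{Ho}. For $c_i\in S(M_i,\fg)$, the symbol $c_1\#c_2$ of $c_1^wc_2^w$ differs from the sum of the terms of order $k<K$ of its asymptotic expansion by an element of $S(M_1M_2h^K,\fg)$. Symbols in $S(1,\fg)$ give bounded operators on $L^2$. For periodic symbols this also holds on $L^2(\T^2)$, since the kernels decay rapidly off the diagonal. For symbols in $\cS(M)$ the gain is larger than $h$.

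\begin{pro}
\label{pro:comp}
Let $F\in\cS(M)$ and $F_i\in\cS(M_i)$. Then
\begin{gather}
\label{eq:comp}
F_1\#F_2-F_1F_2\in S(M_1M_2\nu^{-1},\fg),\\
\label{eq:comm}
[T,F^w]-(F^\bullet)^w\in{\rm Op}\,S(M,\fg).
\end{gather}
\end{pro}
\noindent
Proof: Since $h^4\leq C\La^{-1}\leq C\nu^{-1}$, it suffices to examine the terms of order $k=1,2,3$ in $F_1\#F_2$. Such a term contains $k$ derivatives in $x$ and $k$ derivatives in $\xi$. Expand it by the chain rule, and let $i$ be the total number of $\beta$ derivatives of $F_1$ and $F_2$ in a resulting product. That product belongs to
\[
\cS\big(M_1M_2\La^{-k}(\La/\nu)^i\big).
\]
The products with $i=2k$ add up to a multiple of $\dif_\beta^kF_1\,\dif_\beta^kF_2\,\{b,b\}^k$, which is zero. For $i\leq2k-1$ we have
\[
\La^{-k}(\La/\nu)^i\leq C\nu^{-1}(\La/\nu^2)^{k-1}\leq C\nu^{-1}.
\]
This proves \eqref{eq:comp}.

Next write $T=\dif_t+i(V\cdot\xi)^w-\frac12\Div V$. The leading symbol of the commutator is $\dif_tF+\{V\cdot\xi,F\}$, computed after substituting $\beta=b$. It equals $F^\bullet$ modulo $\cS(M)$. The symbol $V\cdot\xi\in\cS(\La)$ does not depend on $\beta$, so the terms of order $k=2,3$ belong to $\cS(M\La\nu^{-k})\subset\cS(M)$. The remainder belongs to $S(M\La h^4,\fg)\subset S(M,\fg)$.
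\qed

\section{Energy estimates}

\subsection{The basic estimate}
\label{sec:basic}

For $\bu=(u,z)$ we define a norm, depending on $t$, by
\[
\|\bu\|_*^2=\|(\nu^{1/2})^wu\|^2+\|(\nu^{-1/2})^wz\|^2+\|u\|_{-1}^2+\|z\|_{-2}^2 .
\]
Since $h\leq C\La^{-1/4}$, the operators $(\nu^{\pm1/2})^w$ have parametrices with errors of arbitrarily low order. Hence
\begin{equation}
\label{eq:bd}
\|c_+^wu\|+\|c_-^wz\|\leq C\|\bu\|_*\quad\text{for }c_\pm\in S(\nu^{\pm1/2},\fg).
\end{equation}
From $\La^{1/2}\leq\nu\leq C\La$ we also get
\begin{equation}
\label{eq:sand}
c\,(\|u\|_{1/4}+\|z\|_{-1/2})\leq\|\bu\|_*\leq C(\|u\|_{1/2}+\|z\|_{-1/4}).
\end{equation}

\begin{pro}
\label{pro:en}
Smooth solutions of \eqref{eq:red} satisfy, with $\bff=(f,f')$,
\[
\|\bu(t)\|_*\leq C\Big(\|\bu(0)\|_*+\int_0^t\|\bff\|_*\,dt'\Big),\qquad 0\leq t\leq t_0 .
\]
The same constant serves for all coefficients $V,B,m,A_i$ in a $C^\infty$ neighborhood of the given ones.
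\end{pro}
\noindent
Proof: Fix $n\geq\sup_t\|\rho^w\|_{L^2\to L^2}$ and let $W=\exp(-n\theta)\in\cS(1)$. Then $W^\bullet=-nj^2W$. Put
\[
p=(W\mu^{1/2})^wu,\qquad q=(W\mu^{-1/2})^wz+(W\mu^{-1/2}\kappa)^wu .
\]
We write $\equiv$ for equality up to a term whose $L^2$ norm is at most $C(\|\bu\|_*+\|\bff\|_*)$. By \eqref{eq:bd}, all the terms of \eqref{eq:red} that contain $A_i$ or $\bff$ contribute errors of this kind to $Tp$ and $Tq$. For $A_2$ we use $\nu^{1/2}\La^{-1}\leq C\nu^{-1/2}$, and for $A_4$ we use $b\in S(\nu,\fg)$.

In the products below, the total weight is at most $\nu^{3/2}$ on $u$ and at most $\nu^{1/2}$ on $z$. The remainders in Proposition \ref{pro:comp} are therefore errors of the same kind. We obtain
\begin{align*}
Tp&\equiv\big(W\mu^{1/2}(\kappa-nj^2)\big)^wu+(W\mu^{1/2})^wz,\\
Tq&\equiv\big(W\mu^{-1/2}(-\kappa-nj^2)\big)^wz-\big(W\mu^{-1/2}(\beta^2+m)\big)^wu\\
&\quad+\big(W\mu^{-1/2}(\kappa^\bullet-\kappa^2-nj^2\kappa)\big)^wu+(W\mu^{-1/2}\kappa)^wz .
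\end{align*}
In $Tq$ the two terms with $\kappa$ acting on $z$ cancel. By \eqref{eq:id} and \eqref{eq:comp},
\begin{equation}
\label{eq:pq}
\left\{\begin{array}{l}
Tp\equiv\mu^wq-n\,j^wj^wp,\\[2pt]
Tq\equiv-\mu^wp-n\,j^wj^wq+j^w\rho^wj^wp .
\end{array}\right.
\end{equation}
The operators $\mu^w$ and $j^w$ are symmetric, and $V\cdot\nabla$ is antisymmetric up to a bounded function. Hence
\begin{align*}
\tfrac12\tfrac{d}{dt}(\|p\|^2+\|q\|^2)&\leq-n(\|j^wp\|^2+\|j^wq\|^2)+\|\rho^wj^wp\|\,\|j^wq\|\\
&\quad+C\|\bu\|_*(\|\bu\|_*+\|\bff\|_*).
\end{align*}
By the choice of $n$, the first line on the right is non-positive.

Let $E=\|p\|^2+\|q\|^2+\|u\|_{-1}^2+\|z\|_{-2}^2$. The derivative of the last two terms is estimated directly from \eqref{eq:red} and \eqref{eq:sand}. This gives
\[
E'\leq C\|\bu\|_*(\|\bu\|_*+\|\bff\|_*).
\]
It remains to show that $E\approx\|\bu\|_*^2$. The upper bound is \eqref{eq:bd}. For the lower bound, apply $(W^{-1}(\nu/\mu)^{1/2})^w$ to $p$ and $(W^{-1}(\mu/\nu)^{1/2})^w$ to $q$. By \eqref{eq:comp},
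\[
\|(\nu^{1/2})^wu\|+\|(\nu^{-1/2})^wz\|\leq C(\|p\|+\|q\|+\|u\|+\|z\|_{-3/4}).
\]
By interpolation and \eqref{eq:sand}, $\|u\|+\|z\|_{-3/4}\leq\varepsilon\|\bu\|_*+C_\varepsilon E^{1/2}$. So the norms are equivalent, and Gronwall's lemma gives the estimate.

Only finitely many seminorms of the coefficients, and the constant $\delta$ in the proof of Lemma \ref{lem:mu}, have been used. This gives the uniformity.
\qed

\subsection{Solvability and tame estimates}
\label{sec:tame}

Put $\|\bu\|_{(s)}=\|u\|_s+\|z\|_{s-1}$. By \eqref{eq:sand},
\begin{equation}
\label{eq:sand2}
c\|\bu\|_{(0)}\leq\|\bu\|_*\leq C\|\bu\|_{(1)}.
\end{equation}

\begin{lemma}
\label{lem:ex}
For smooth $\bff$ and $\bu(0)$, the system \eqref{eq:red} has a unique smooth solution on $[0,t_0]$.
\end{lemma}
\noindent
Proof: Conjugation by $\langle D\rangle^s$ changes only the operators $A_i$. Reversal of time, together with $z\mapsto-z$, preserves both the form \eqref{eq:red} and the condition \eqref{eq:S}. If $(u',z')$ is the unknown of the adjoint system, then $(z',-u')$ satisfies a system of the form \eqref{eq:red} with the same $V,b,m$.

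So Proposition \ref{pro:en} and \eqref{eq:sand2} give a priori estimates, with the loss of one derivative, in all Sobolev spaces and in both time directions, for the system and for its adjoint. The usual duality argument \cite[Section 23.1]{Ho} gives the assertion.
\qed

\begin{pro}
\label{pro:tame}
Let $U^a\in C^\infty([0,t_0]\times\T^2)^2$ satisfy $|\eta|<1$ and \eqref{eq:S} on $[0,t_0]$. Then $\Phi(U)=(\cF(U),U|_{t=0})$ satisfies the assumptions of Theorem \ref{thm:nm} in a neighborhood of $U^a$.
\end{pro}
\noindent
Proof: By Lemma \ref{lem:dn}, condition \eqref{eq:S} and Proposition \ref{pro:en} hold uniformly for $U$ near $U^a$. Lemmas \ref{lem:lin}, \ref{lem:red} and \ref{lem:ex} show that $d\Phi(U)$ is bijective. The changes of unknown in these lemmas are tame in both directions, so it suffices to estimate $\bu$.

Write \eqref{eq:red} as $\dif_t\bu=\cL\bu+\bff$, put $\Theta=(U,\dif_tU,J)$, and let $|\cdot|_k$ be the norm of $C^k([0,t_0]\times\T^2)$. By Lemma \ref{lem:dn}(ii) there is $d$ such that $\cL$ is a smooth function of $\Theta(t)\in C^d$, with values in the operators bounded from $\|\cdot\|_{(2)}$ to $\|\cdot\|_{(1)}$. We shrink the neighborhood so that $|\Theta|_{d+2}$ is bounded on it and $|\eta|$ stays away from $1$. Then $\Theta(t)$ stays in a compact subset of $C^d$, on which every derivative of this function is bounded.

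The function $\cL(\Theta)$ commutes with translations in $x$. Hence the iterated commutator $\cL^{(\gamma)}=({\rm ad}\,\dif)^\gamma\cL$ is a sum of terms
\[
d^r\cL(\Theta)[\dif^{\gamma_1}\Theta,\ldots,\dif^{\gamma_r}\Theta],\qquad \gamma_1+\cdots+\gamma_r=\gamma .
\]
By interpolation,
\begin{equation}
\label{eq:Lg}
\|\cL^{(\gamma)}{\mathbf v}\|_{(1)}\leq C_\gamma(1+|\Theta|_{d+|\gamma|})\|{\mathbf v}\|_{(2)} .
\end{equation}
This also holds when $\gamma$ contains derivatives in $t$.

Let $k\geq2$ and $N_k=\sum_{|\alpha|\leq k}\|\dif_x^\alpha\bu\|_*$, so that $c\|\bu\|_{(k)}\leq N_k\leq C\|\bu\|_{(k+1)}$. For $|\alpha|\leq k$ we have
\[
(\dif_t-\cL)\dif_x^\alpha\bu=\dif_x^\alpha\bff+\sum_{0<\gamma\leq\alpha}\binom\alpha\gamma\cL^{(\gamma)}\dif_x^{\alpha-\gamma}\bu .
\]
If $|\gamma|=1$, then \eqref{eq:red} shows that
\[
\cL^{(\gamma)}\in\begin{pmatrix}\Psi^1&\Psi^{-1}\\ \Psi^1b^w+\Psi^1&\Psi^1\end{pmatrix}.
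\]
Since $\Psi^1=\Psi^0\dif_1+\Psi^0\dif_2+\Psi^0$, the bound \eqref{eq:bd} gives $\|\cL^{(\gamma)}\dif_x^{\alpha-\gamma}\bu\|_*\leq CN_k$. If $|\gamma|=l\geq2$, then \eqref{eq:sand2}, \eqref{eq:Lg} and interpolation bound the same norm by
\[
C(1+|\Theta|_{d+l})\|\bu\|_{(k-l+2)}\leq C\big(\|\bu\|_{(k)}+|\Theta|_{d+k}\|\bu\|_{(2)}\big).
\]
We apply Proposition \ref{pro:en} and Gronwall's lemma, first for $k=2$ and then for general $k$. With $D_k=\|\bu(0)\|_{(k)}+\sup_t\|\bff\|_{(k)}$, the result is
\begin{equation}
\label{eq:tame}
\sup_t\|\bu\|_{(k)}\leq C_k\big(D_{k+1}+|\Theta|_{d+k}D_3\big).
\end{equation}

To include time derivatives, put $Y_k(\bu)=\sup_t\sum_{|\alpha|\leq k}\|\dif_{t,x}^\alpha\bu\|_{(1)}$. We use the equation and \eqref{eq:Lg} to replace derivatives in $t$ by derivatives in $x$, one at a time. This gives
\[
Y_k(\bu)\leq C_k\Big(\sup_t\|\bu\|_{(k+1)}+Y_{k-1}(\bff)+\sum_{l=1}^{k-1}(1+|\Theta|_{d+l})Y_{k-l}(\bu)\Big).
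\]
By \eqref{eq:tame}, induction on $k$ and interpolation, $Y_k(\bu)$ satisfies a tame estimate. Continuity in $U$ follows by applying these estimates to the difference of two solutions.
\qed

\subsection{Proof of Theorem \ref{thm:wp}}

The equations \eqref{eq:main} determine all the time derivatives of $U$ at $t=0$. By Borel's lemma there is a smooth $U^a$ with $U^a(0)=U_0$ such that $R=\cF(U^a)$ vanishes to infinite order at $t=0$. Condition \eqref{eq:S} is open, so $U^a$ satisfies it on some interval $[0,t_0]$. By Proposition \ref{pro:tame} and Theorem \ref{thm:nm}, $\Phi$ has a smooth tame inverse near $(R,U_0)$.

Let $\chi\in C^\infty(\R)$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. Then $R_\delta=\chi(t/\delta)R$ tends to $R$ in $C^\infty$ as $\delta\to0$. Fix a small $\delta$. For $U_0'$ near $U_0$, the function
\[
U'=\Phi^{-1}(R_\delta,U_0')
\]
solves \eqref{eq:main} on $[0,\delta]$ and satisfies \eqref{eq:S} there. It is a smooth tame function of $U_0'$, which implies \eqref{eq:lip}.

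For uniqueness, let $U''$ be another smooth solution with the same initial value, and put $\dot U=U''-U'$. By Lemma \ref{lem:dn}(ii) there is $d$ such that
\begin{equation}
\label{eq:quad}
\|d\cF(U')\dot U\|_1\leq C\|\dot U\|_d^2
\end{equation}
at each time when $\|\dot U\|_d$ is small. Proposition \ref{pro:en}, \eqref{eq:sand2} and interpolation give, for small $t$,
\[
\sup_{[0,t]}\|\dot U\|\leq C\sup_{[0,t]}\|\dot U\|\ \sup_{[0,t]}\|\dot U\|_{2d}.
\]
The last factor tends to $0$ with $t$, so $\dot U=0$ near $t=0$. The same argument applies from any later initial time. Hence $\dot U=0$ on $[0,\delta]$.
\qed

\section{Proof of Theorem \ref{thm:ip}}

Suppose that \eqref{eq:main} is well-posed at $U_0$, and let $U$ be the solution on $[0,t_0]$. Let $\bar x$ be a point where $\fa<0$ and $\fe=0$ at $t=0$.

\begin{lemma}
\label{lem:wkb}
For every $K$ there are real smooth functions $(u_\epsilon,w_\epsilon)$, $0<\epsilon\ll1$, with the following properties. They satisfy \eqref{eq:lin} with right-hand sides that are $O(\epsilon^K)$ in $L^2$, uniformly on $[0,t_0]$. They are $O(\epsilon^K)$ in $L^2$ at $t=t_0$. Finally,
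\[
\|u_\epsilon(0)\|\geq c\,\epsilon^4,\qquad \|u_\epsilon(0)\|_k\leq C_k\,\epsilon^{-6k}.
\]
\end{lemma}
\noindent
Proof: Take coordinates $y=(y_1,y_2)$ centered at $\bar x$ and transport them by the flow of $V$. Then $T=\dif_t$ and $X=X_1\dif_{y_1}+X_2\dif_{y_2}$, and $[T,X]$ has the coefficients $\dif_tX_1$, $\dif_tX_2$. We choose the coordinates and an integer $r$ as follows.

If $B(0,\bar x)\neq0$, we arrange that $X=\dif_{y_1}$ at $t=0$. Then $\fe=0$ gives $X_2=O(t|y|+t^2)$, and we put $r=1$.

If $B(0,\bar x)=0$, we arrange by a linear change that $\dif_tX_2(0,0)=0$. Then $X_1=O(|y|+t)$ and $X_2=O(|y|+t^2)$, and we put $r=4$.

Set $t=\epsilon^3\tau$ and $y=\epsilon^rY$. We look for a solution of \eqref{eq:red} with $\bff=0$ in the form
\[
u=\exp(iy_2/\epsilon^6)\,a(\tau,Y),\qquad z=\epsilon^{-3}\exp(iy_2/\epsilon^6)\,a'(\tau,Y),
\]
with amplitudes compactly supported in $Y$. Since $r<6$, an operator in $\Psi^s$ acts on such amplitudes as $\epsilon^{-6s}$ times an asymptotic power series in $\epsilon$. The coefficients of the series are differential operators in $Y$, polynomial in $(\tau,Y)$. The leading coefficient is the principal symbol at $t=0$, $y=0$ and the covector $dy_2$. The remainders grow at most polynomially in $\tau$.

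In both cases our choice of $r$ makes the series of $\epsilon^3X$ start with a positive power of $\epsilon$. The series of $\epsilon^6m^w$ starts with a negative constant $-\sigma^2$, $\sigma>0$. Thus \eqref{eq:red} becomes
\[
\dif_\tau a=a'+O(\epsilon),\qquad \dif_\tau a'=\sigma^2a+O(\epsilon),
\]
where $O(\epsilon)$ stands for a series of the above kind, without constant term, applied to $(a,a')$.

We solve this in powers of $\epsilon$, starting from
\[
(a,a')=(1,-\sigma)\exp(-\sigma\tau)\,a_0(Y),\qquad 0\neq a_0\in C_0^\infty,\ a_0\text{ real}.
\]
At each step the source is $\exp(-\sigma\tau)$ times a polynomial in $\tau$ with coefficients in $C_0^\infty$, and the constant coefficient system has a solution of the same form. Such functions are bounded for $\tau\geq0$ and are $O(\epsilon^\infty)$ at $\tau=t_0\epsilon^{-3}$.

Truncate the series at a high order, put $w=(G+1)^{-1}z$, and take real parts. This is allowed because \eqref{eq:lin} is real. The bounds at $t=0$ follow from the form of the leading term.
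\qed

\medskip
Let $U^s$ be the solution with initial value $U_0+s\,(0,u_\epsilon(0))$, where $s>0$ is small, and put
\[
u=\eta^s-\eta,\qquad w=\psi^s-\psi-Zu .
\]
Apply \eqref{eq:lip} with $l=d$, where $d$ is as in \eqref{eq:quad}. Then $\|u\|+\|w\|\leq Cs\,\epsilon^{-6k}$, with $k$ independent of $K$. By \eqref{eq:quad}, for fixed $\epsilon$ the pair $(u,w)$ satisfies \eqref{eq:lin} with right-hand sides $O(s^2)$.

The operators $G$ and $\fa-XG_+^{-1}\Div(B\,\cdot)$ are symmetric. Therefore the derivative of
\[
I(t)=\int_{\T^2}(u_\epsilon w-w_\epsilon u)\,dx
\]
involves only the right-hand sides of the two systems. Since $I(0)=s\|u_\epsilon(0)\|^2$, we get
\[
c\,s\,\epsilon^8\leq|I(t_0)|+\int_0^{t_0}|I'|\,dt\leq C_K\,s\,\epsilon^{K-6k}+C_\epsilon s^2 .
\]
Choose $K>6k+8$, divide by $s$, and let first $s\to0$ and then $\epsilon\to0$. This is a contradiction.
\qed

\end{document}
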